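\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{example}{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\net}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\graft}{\mathsf{graft}}
\newcommand{\mk}{\mathsf{mark}}
\newcommand{\glue}{\mathsf{glue}}
\newcommand{\rt}{\mathsf{root}}
\newcommand{\cl}{\mathsf{close}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Y}{Y}
\DeclareMathOperator{\wt}{wt}

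\title[Jack characters and connection coefficients]{Jack characters and connection coefficients\\ via flows in networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every value of the Jack parameter, we write the Jack characters as positive combinations of signed numbers of embeddings of bipartite graphs in a Young diagram. This proves the main conjecture of Do{\l}\k{e}ga, F\'eray and \'Sniady with graphs in place of maps. The objects behind the formula also compute the connection coefficients of Goulden and Jackson. We deduce that these coefficients are polynomial in a dilation parameter, and that the positivity predicted by the $b$-conjecture holds, up to an explicit sign, at every non-positive integer value of this parameter. The coefficients of Kerov polynomials are among the values at zero. The $b$-conjecture itself remains open.
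\end{abstract}

\maketitle

\section{Introduction}

\subsection{Jack characters}

\subsubsection{Background}
Jack polynomials $J_\lambda$ depend on a parameter $\alpha$. Up to normalization, they are the Schur polynomials for $\alpha=1$ and the zonal polynomials for $\alpha=2$. At these two values, their coefficients in the power-sum basis are related to maps in two opposite ways.

On the one hand, maps with prescribed degrees are counted by sums of products of three such coefficients \cite{GJ96a,GJ96b}. On the other hand, a single coefficient is a signed sum, over maps, of numbers of embeddings in the diagram $\lambda$. Formulas of the second kind are called \emph{Stanley formulas}. They are due to F\'eray \cite{Fer10} for $\alpha=1$ and to F\'eray and \'Sniady \cite{FS11} for $\alpha\in\{2,\frac12\}$.

The article \cite{FS11} leaves two questions. Is there a Stanley formula for every $\alpha$? How are the two opposite pictures related? We treat both with a single family of combinatorial objects.

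\subsubsection{Notation}
We follow \cite{Mac95} for symmetric functions. Throughout, $\alpha>0$ is real, $\N=\{0,1,\dots\}$, and $J_\lambda$ is viewed as a polynomial in $p_1,p_2,\dots$. The \emph{Jack characters} $\Sigma_\mu$ and their \emph{cumulants} $\kappa_\mu$ are defined by
\begin{align*}
J_\lambda(p_1+1,p_2,p_3,\dots)&=\sum_\mu \Sigma_\mu(\lambda)\frac{p_\mu}{z_\mu},\\
\alpha\log J_\lambda(p_1+1,p_2,p_3,\dots)&=\sum_{\mu\ne\emptyset}\kappa_\mu(\lambda)\frac{p_\mu}{z_\mu}.
\end{align*}
The first normalization is that of \cite{FS11}. Equivalently,
\begin{equation}\label{eq:moments}
\Sigma_\mu=\sum_\Pi\ \prod_{I\in\Pi}\frac{\kappa_{(\mu_i)_{i\in I}}}{\alpha},
\end{equation}
where $\Pi$ runs over the set partitions of $\{1,\dots,\ell(\mu)\}$.

Our weights are polynomials in two variables, $b$ of degree $1$ and $e$ of degree $2$. In every identity involving Jack polynomials they are specialized to
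\[ b=\alpha-1,\qquad e=\alpha. \]

\subsection{The main result 1: a positive Stanley formula}

Let $G$ be a bipartite graph without isolated vertices, with $v_\bullet(G)$ \emph{row vertices} and $v_\circ(G)$ \emph{column vertices}. Put $v=v_\bullet+v_\circ$. An \emph{embedding} of $G$ in $\lambda$ is a map $\phi$ from the vertices to the positive integers such that $\phi(c)\le\lambda_{\phi(a)}$ whenever a column vertex $c$ is adjacent to a row vertex $a$. Let $N_G(\lambda)$ be the number of embeddings.

\begin{theorem}\label{thm:stanley}
For every non-empty partition $\mu$ and every Young diagram $\lambda$,
\begin{equation}\label{eq:stanley}
\kappa_\mu(\lambda)=(-1)^{|\mu|}\sum_G m_{\mu,G}\,(-\alpha)^{v_\circ(G)}N_G(\lambda).
\end{equation}
The sum is finite and runs over connected bipartite graphs. The weight $m_{\mu,G}$ belongs to $\N[b,e]$, does not depend on $\lambda$, and is homogeneous of degree $|\mu|-\ell(\mu)+2-v(G)$.
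\end{theorem}

The weights are constructed in Section~\ref{sec:networks}, and the theorem is proved in Section~\ref{sec:characters}.

\begin{example}
For $\mu=(2)$, the two paths with two edges have weight $1$ and the single edge has weight $b$. Hence
\[ \kappa_{(2)}(\lambda)=\alpha^2\sum_i\lambda_i^2-\alpha\sum_j(\lambda'_j)^2-\alpha b\,|\lambda| . \]
For $\alpha=2$ this agrees with the value of $\Sigma_{(2)}=\kappa_{(2)}/\alpha$ computed in \cite{FS11}.
\end{example}

In the normalization of Do{\l}\k{e}ga, F\'eray and \'Sniady \cite{DFS14}, the theorem reads as follows.

\begin{corollary}\label{cor:dfs}
Put $\gamma=(1-\alpha)/\sqrt\alpha$. There are polynomials $\wt_{\mu,G}\in\N[\gamma]$ such that
\[
\frac{\Sigma_\mu}{\sqrt\alpha^{\,|\mu|-\ell(\mu)}}=(-1)^{\ell(\mu)}\sum_G(-1)^{v_\bullet(G)}\wt_{\mu,G}(\gamma)\,\sqrt\alpha^{\,v_\circ(G)-v_\bullet(G)}N_G .
\]
If $G$ has $k$ components, then $\wt_{\mu,G}$ has degree at most $|\mu|-\ell(\mu)+2k-v(G)$ and has the parity of this number.
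\end{corollary}

The Main Conjecture of \cite{DFS14} is this statement, with rational weights, and with the additional demand that each $G$ be the graph of a non-oriented map of face-type $\mu$.

For general $\alpha$, an expansion in the functions $N_G$ was known to exist, without any control of the signs \cite{DFS14}. Positive expansions were known on rectangular diagrams \cite{DFS14} and for the top-degree part \cite{Sni19}. Ben Dali and Do{\l}\k{e}ga \cite{BDD23} found a positive formula in terms of layered maps, which proves Lassalle's conjecture \cite{Las08} on Stanley's coordinates. Their weights depend on how the vertices are placed in the rows of $\lambda$, so their formula is not a combination of the functions $N_G$.

\subsection{The main result 2: connection coefficients at non-positive dilations}

\subsubsection{The $b$-conjecture}
Goulden and Jackson \cite{GJ96a} defined coefficients $h_{\rho,\nu,\pi}$ by
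\[
\alpha\log\sum_\lambda\frac{J_\lambda(p)J_\lambda(q)J_\lambda(p')}{\langle J_\lambda,J_\lambda\rangle_\alpha}
=\sum_{n\ge1}\frac1n\sum_{\rho,\nu,\pi\vdash n}h_{\rho,\nu,\pi}\,p_\rho\, q_\nu\, p'_\pi .
\]
Their \emph{$b$-conjecture} states that $h_{\rho,\nu,\pi}\in\N[b]$. Polynomiality was proved in \cite{DF17}, integrality in \cite{Moz26}, and positivity of the sums over all $\pi$ of a given length in \cite{CD22}. A version with coefficients in $\N[b,e]$ is conjectured in \cite{Moz26}, and an operator version in \cite{Thi26}.

Replace $p'_1$ by $p'_1+1$ and write the series above as $\sum_\mu H_\mu(p,q)\,p'_\mu/z_\mu$. For $\rho,\nu\vdash n$ and $|\mu|\le n$,
\begin{equation}\label{eq:Hh}
[p_\rho q_\nu]H_\mu=\frac{z_\mu}{n}\binom{n-|\mu|+m_1(\mu)}{m_1(\mu)}\,h_{\rho,\,\nu,\,\mu1^{n-|\mu|}} .
\end{equation}
For $|\mu|>n$ the left-hand side is zero. Every coefficient $h$ occurs in \eqref{eq:Hh}.

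\subsubsection{Dilations}
For a positive integer $t$, let $t\rho=(t\rho_1,t\rho_2,\dots)$.

\begin{theorem}\label{thm:dilation}
Let $\mu,\rho,\nu$ be non-empty partitions with $|\rho|=|\nu|$, and put $d=|\mu|+1-\ell(\rho)-\ell(\nu)$. There is a polynomial $P^\mu_{\rho,\nu}(t)$ of degree at most $d$, whose coefficients lie in $\Q[b,e]$ and are homogeneous of degree $d+1-\ell(\mu)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $P^\mu_{\rho,\nu}(t)=[p_{t\rho}\,q_{t\nu}]H_\mu$ for every integer $t\ge1$;
\item $(-1)^dP^\mu_{\rho,\nu}(-t)\in\N[b,e]$ for every integer $t\ge0$.
\end{enumerate}
\end{theorem}

The $b$-conjecture is a statement about the values of these polynomials at positive integers. Part (b) is the same statement at all other integers, with no restriction on the three partitions. The proof, given in Section~\ref{sec:flows}, also identifies what the numbers in (b) count.

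\begin{example}
For $\rho=\nu=(1)$ one finds
\[ P^{(2)}_{\rho,\nu}(t)=b\,(t-1),\qquad P^{(3)}_{\rho,\nu}(t)=(2b^2+e)\,\frac{(t-1)(t-2)}2 . \]
Setting $t=3$ in the second polynomial gives $h_{(3),(3),(3)}=2b^2+b+1$.
\end{example}

\subsection{The main result 3: Kerov polynomials as values at zero}

Let $R_2,R_3,\dots$ be the free cumulants of a Young diagram, and let $\alpha\lambda$ be the diagram $\lambda$ with its rows stretched by the factor $\alpha$. By Lassalle \cite{Las09}, there is a polynomial $K_\mu$ such that
\[ \kappa_\mu(\lambda)=K_\mu\big(R_2(\alpha\lambda),R_3(\alpha\lambda),\dots\big). \]
Up to normalization, it is the generalized Kerov polynomial of \cite{FS11}.

\begin{theorem}\label{thm:kerov}
Let $\nu$ be a non-empty partition of $n$, and let $s_i$ be the number of its parts equal to $i-1$. Then
\[ \big[R_2^{s_2}R_3^{s_3}\cdots\big]K_\mu=P^\mu_{1^n,\,\nu}(0). \]
\end{theorem}

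Thus a coefficient of a Kerov polynomial is a Goulden--Jackson coefficient at dilation zero. This gives, for all $\alpha$, a link of the kind asked for in \cite{FS11} and \cite{DFS14}. The proof is in Section~\ref{sec:kerov}.

The case $t=0$ of Theorem~\ref{thm:dilation}(b) shows in particular that $(-1)^{\ell(\mu)-1}K_\mu$ has coefficients in $\N[1-\alpha,\alpha]$, which is the positivity conjectured in \cite{Las09}. It was already observed in \cite{DFS14} that a positive Stanley formula has this consequence.

\begin{example}
We have $K_{(2)}=R_3-bR_2$ and $K_{(3)}=R_4-3bR_3+(2b^2+\alpha)R_2$. The coefficients of $R_2$ are the values at $t=0$ of the two polynomials in the previous example.
\end{example}

\subsection{What is not proved}
We do not prove the $b$-conjecture: at positive dilations our formula is an alternating sum. We also do not prove the conjecture of \cite{DFS14} in its form with maps. For instance, when $\mu=(5)$ our sum contains the complete bipartite graph with three row vertices and two column vertices, which has too many edges to come from a map of face-type $\mu$.

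\subsection{Related methods}
The only non-elementary input on Jack polynomials in the proofs of Theorems~\ref{thm:stanley} and~\ref{thm:dilation} is the Lax operator of Nazarov and Sklyanin \cite{NS13}. Its eigenvectors were studied in \cite{MM23}. It was applied to Jack characters in \cite{BDD23}, and to the series in three alphabets in \cite{BD25,Thi26}. Signed formulas for the structure coefficients of Jack characters appear in \cite{BD24}.

The use of Ehrhart theory for double Hurwitz numbers goes back to \cite{GJV05,CJM11}; see \cite{CD22,FHKM25} for piecewise polynomiality in the Jack case. The connection between Kerov polynomials and transportation problems comes from \cite{DFS10}. In our formula the sign of each term is determined by the dimension of a weighted polytope, so that Ehrhart reciprocity removes all the signs at once.

\subsection{Overview of the paper}
Section~\ref{sec:networks} defines the networks and their weights. Sections~\ref{sec:characters}, \ref{sec:flows} and~\ref{sec:kerov} contain the proofs of the main results 1, 2 and 3, in this order.

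\section{Networks}\label{sec:networks}

\subsection{Definitions}

\begin{definition}
A \emph{network} $\net$ is a finite, connected, acyclic directed multigraph with at least one edge, together with a finite multiset of \emph{marks}. Each mark is a non-empty set of edges. The sources are called \emph{columns}, the sinks \emph{rows}, and the other nodes \emph{hubs}. A \emph{rooted} network has a distinguished row. We also allow the \emph{trivial} rooted network $1$, which is a root with no edges.
\end{definition}

Networks are taken up to isomorphism. Let $v(\net)$ be the total number of rows and columns, and put
\[ \delta(\net)=\#\text{edges}-\#\text{hubs}+\#\text{marks}. \]
The \emph{shadow} $G(\net)$ is the bipartite graph on the rows and columns in which a column is adjacent to a row if a directed path leads from the first to the second.

The shadow is connected. Indeed, for each node, the columns from which it can be reached and the rows which can be reached from it lie in one component of $G(\net)$. This component is the same for the two ends of any edge.

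\subsection{Operations}
Let $\varepsilon$ be the rooted network with one edge and no marks. To \emph{mark a row} means to add, as a new mark, the set of edges entering that row. The following operations keep all existing marks and are extended multilinearly. Below, $\net'$ is any rooted network, and $\net$ is a non-trivial rooted network except in the first and last items.
\begin{itemize}
\item The product of two rooted networks identifies their roots. Its unit is $1$.
\item $\cl(\net)$ turns the root into an ordinary row.
\item $\graft(\net,\net')$ turns the root of $\net$ into a hub and draws two edges out of it. One goes to a new root. The other goes to the root of $\net'$, which becomes an ordinary row.
\item $\mk(\net)$ marks the root.
\item $\glue(\net)$ is the sum, over the ordinary rows $a$ of $\net$, of the networks obtained by marking $a$ and then identifying it with the root.
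\item For an unrooted network $\net$, $\rt(\net)$ is the sum, over its rows $a$, of the networks obtained by marking $a$ and making it the root.
\end{itemize}
None of these operations creates a directed cycle, since they only identify sinks or add edges ending at sinks.

\subsection{The recursion}
We use formal series in $y,r_1,r_2,\dots$, graded by $\deg y=1$ and $\deg r_k=k$. The notation $[\,\cdot\,]_+$ removes negative powers of $y$. Put
\[ \nabla=e\sum_{k\ge1}k\,y^k\frac{\partial}{\partial r_k}. \]
For a series $B$ divisible by $y$, let $A=1/(1-B)$, let $A_{<k}$ be the part of $A$ of degree less than $k$ in $y$, and define
\begin{equation}\label{eq:T}
\T(B)=A\,(b\,y\partial_y+\nabla)B+\sum_{k\ge1}r_k\big[y^{-k}A_{<k}\,B\big]_+ .
\end{equation}

For a series $W$ and a non-empty partition $\mu$, let $W_\mu$ be the coefficient of $y^{\mu_1}r_{\mu^-}/z_{\mu^-}$ in $W$, where $\mu^-=(\mu_2,\mu_3,\dots)$. When $k$ is a part of $\mu$, we have $k\,\partial_{r_k}(r_\mu/z_\mu)=r_{\mu\setminus k}/z_{\mu\setminus k}$. Therefore
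\begin{equation}\label{eq:coef}
W=\sum_k k\,y^k\partial_{r_k}\sum_\mu c_\mu\frac{r_\mu}{z_\mu}\quad\Longrightarrow\quad W_\mu=c_\mu .
\end{equation}

We define series $\bA,\bB$ with values in rooted networks, and a series $\bH$ with values in unrooted networks, by
\begin{gather}
\bA=\frac1{1-\bB},\qquad \bH_\mu=\big(\cl(\bA-1)\big)_\mu,\qquad \bH=\sum_{\mu\neq\emptyset}\bH_\mu\frac{r_\mu}{z_\mu},\label{eq:AH}\\
\bB=y\Big(\varepsilon+\graft(\bB,\bA)+\T(\bB)+\rt(\bH)+\bA\,(b\,\mk+e\,\glue)\bB\Big).\label{eq:rec}
\end{gather}

\begin{lemma}\label{lem:rec}
These equations have a unique solution. Each $\bH_\mu$ is a finite sum $\sum_\net m_{\mu,\net}\,\net$ with $m_{\mu,\net}\in\N[b,e]$. Every network which occurs satisfies $\delta(\net)\le|\mu|$, and $m_{\mu,\net}$ is homogeneous of degree $|\mu|-\ell(\mu)+2-v(\net)$.
\end{lemma}

\begin{proof}
All the operations inside the parentheses of \eqref{eq:rec} respect the grading in $y$ and $r$. So the part of $\bB$ of degree $m+1$ is a finite sum of non-trivial networks, determined by the parts of degree at most $m$.

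The $\N[b,e]$-span of the elements $y^kr_\pi/z_\pi$ is stable under products, under multiplication by $r_k$, and under $k\partial_{r_k}$. This proves that $m_{\mu,\net}\in\N[b,e]$.

We claim that every term $b^ie^jy^kr_\pi\net$ of $\bA$ or $\bB$ satisfies
\[ k+|\pi|=v(\net)-1+i+2j+\ell(\pi),\qquad \delta(\net)\le k+|\pi| . \]
All the quantities compared here are additive under products. In \eqref{eq:rec}, the factor $y$ adds $1$ to $k+|\pi|$. Each operation in the parentheses adds at most $1$ to $\delta$, and adds exactly $1$ to the right-hand side of the equality:
\begin{itemize}
\item $\varepsilon$ and $\graft$ increase $v-1$ by $1$;
\item $b\,y\partial_y$ and $b\,\mk$ increase $i$ by $1$;
\item $\nabla$ and $e\,\glue$ increase $j$ by $1$, and decrease $\ell(\pi)$ or $v$ by $1$;
\item the last term of \eqref{eq:T}, and the passage from $\bA$ to $\rt(\bH)$, increase $\ell(\pi)$ by $1$.
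\end{itemize}
The claim follows by induction. Taking $k=\mu_1$ and $\pi=\mu^-$ ends the proof.
\end{proof}

The weights of Theorem~\ref{thm:stanley} are
\begin{equation}\label{eq:weights}
m_{\mu,G}=\sum_{\substack{\net\text{ without marks}\\ G(\net)=G}}m_{\mu,\net}.
\end{equation}

\begin{example}
Up to degree $2$,
\[ \bB=y\,\varepsilon+y^2\big(\graft(\varepsilon,1)+b\,\varepsilon+b\,\mk(\varepsilon)\big)+y\,r_1\big(\varepsilon+\mk(\varepsilon)\big)+\cdots \]
Hence $\bH_{(2)}=\cl\big(\varepsilon^2+\graft(\varepsilon,1)+b\,\varepsilon+b\,\mk(\varepsilon)\big)$.
\end{example}

\section{Formulas for Jack characters}\label{sec:characters}

\subsection{Preliminaries}
On polynomials in $w,p_1,p_2,\dots$, consider the operator
\[ \Gamma_{p,w}f=\sum_{k\ge1}p_k\,[w^{-k}f]_++\alpha\sum_{k\ge1}k\,w^k\frac{\partial f}{\partial p_k}+b\,w\frac{\partial f}{\partial w}, \]
where $[\,\cdot\,]_+$ now refers to $w$. For a Young diagram $\lambda$ with $\ell$ rows, put $d_i=i-1-\alpha\lambda_i$ for $1\le i\le\ell+1$, and
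\[ g_\lambda(u)=\frac1{u-d_{\ell+1}}\prod_{i=1}^{\ell}\frac{u-d_i-1}{u-d_i}. \]
We use the following result, written here with the opposite sign of $u$ to the usual one.

\begin{theorem}[{Nazarov and Sklyanin \cite[Theorem 2]{NS13}; see also \cite[Section 3]{BDD23}}]\label{thm:NS}
The constant term in $w$ of $(u+\Gamma_{p,w})^{-1}J_\lambda$ is $g_\lambda(u)J_\lambda$.
\end{theorem}

Since $d_i+1\le d_{i+1}$, the poles of $g_\lambda$ are simple. Let $X_\lambda$ be the set of poles, and let $c_{\lambda,\xi}\neq0$ be the residue at $\xi\in X_\lambda$.

\begin{lemma}\label{lem:eigen}
There are polynomials $\Phi_{\lambda,\xi}(p,w)$, for $\xi\in X_\lambda$, such that
\[ \sum_\xi\Phi_{\lambda,\xi}=J_\lambda,\qquad -\Gamma_{p,w}\Phi_{\lambda,\xi}=\xi\,\Phi_{\lambda,\xi},\qquad \Phi_{\lambda,\xi}\big|_{w=0}=c_{\lambda,\xi}J_\lambda . \]
\end{lemma}

\begin{proof}
The operator $\Gamma_{p,w}$ preserves the total degree. It is self-adjoint for the positive definite product $\langle fw^j,gw^k\rangle=\delta_{jk}\langle f,g\rangle_\alpha$, because $\alpha k\partial_{p_k}$ is adjoint to multiplication by $p_k$.

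Let $\Phi_\xi$ be the projection of $J_\lambda$ on the $\xi$-eigenspace of $-\Gamma_{p,w}$. Taking residues in Theorem~\ref{thm:NS} gives $\Phi_\xi|_{w=0}=(\operatorname{Res}_\xi g_\lambda)J_\lambda$. Hence
\[ \|\Phi_\xi\|^2=\langle\Phi_\xi,J_\lambda\rangle=(\operatorname{Res}_\xi g_\lambda)\,\|J_\lambda\|^2, \]
so $\Phi_\xi=0$ unless $\xi\in X_\lambda$.
\end{proof}

Write $f\mapsto\widetilde f$ for the substitution $p_k\mapsto\delta_{k1}+(-1)^kr_k$, $w\mapsto-y$. It transforms $-\Gamma_{p,w}$ into the operator
\[ \mathcal L f=[y^{-1}f]_+-\Gamma_{r,y}f . \]
In particular $\mathcal L\widetilde\Phi_{\lambda,\xi}=\xi\widetilde\Phi_{\lambda,\xi}$. Moreover,
\begin{equation}\label{eq:logF}
\alpha\log\widetilde J_\lambda=\sum_{\mu\ne\emptyset}(-1)^{|\mu|}\kappa_\mu(\lambda)\frac{r_\mu}{z_\mu}.
\end{equation}

\subsection{A renewal identity}
The next lemma explains the definition \eqref{eq:T}. The identity \eqref{eq:overshoot} in its proof is the classical formula for the overshoot of a renewal process.

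\begin{lemma}\label{lem:renewal}
Let $F$ be a series with constant term $1$ which does not depend on $y$. Let $A=1/(1-B)$, with $B$ divisible by $y$. Then
\[ \frac{\mathcal L(FA)}{FA}=\frac By-\nabla\log F-\T(B). \]
\end{lemma}

\begin{proof}
We have $[y^{-1}FA]_+=F(A-1)/y=FA\,B/y$. The two derivations in $\Gamma_{r,y}$, applied to $FA$ and divided by $FA$, give $\nabla\log F+A(b\,y\partial_y+\nabla)B$. It remains to show that
\begin{equation}\label{eq:overshoot}
[y^{-k}A]_+\,(1-B)=[y^{-k}A_{<k}B]_+ .
\end{equation}
Multiplying $A=A_{<k}+y^k[y^{-k}A]_+$ by $1-B$ gives
\[ y^k[y^{-k}A]_+(1-B)=1-A_{<k}+A_{<k}B . \]
The left-hand side is divisible by $y^k$, while $1-A_{<k}$ has degree less than $k$ in $y$. Keeping the terms of degree at least $k$ proves \eqref{eq:overshoot}.
\end{proof}

\subsection{An equation indexed by the rows}
Fix a Young diagram $\lambda$ with $\ell$ rows.

\begin{proposition}\label{prop:rows}
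There are series $B_1,\dots,B_\ell$ divisible by $y$ such that, with $A_i=1/(1-B_i)$,
\begin{gather}
\nabla\log\widetilde J_\lambda=\sum_{i=1}^\ell(A_i-1),\label{eq:rowsW}\\
B_i=y\Big(-\alpha\lambda_i+\sum_{j=1}^\ell A_j\,B_{\max(i,j)}+\T(B_i)\Big).\label{eq:rowsB}
\end{gather}
\end{proposition}

\begin{proof}
Let $M$ be the operator on $\R^{\ell+1}$ given by
\[ (Mf)_i=d_if_i-\sum_{j<i}f_j=-\alpha\lambda_if_i+\sum_{j<i}(f_i-f_j). \]
It is a Perelomov--Popov matrix \cite{PP68}. Let $\mathbf 1=(1,\dots,1)$. Solving $(u-M)f=\mathbf 1$ one row at a time gives
\[ f_i(u)=\frac1{u-d_i}\prod_{j<i}\frac{u-d_j-1}{u-d_j}, \]
so that $f_{\ell+1}=g_\lambda$. A point $d_j$ is a pole of $g_\lambda$ unless $j\ge2$ and $d_j=d_{j-1}+1$, and in that case it is a pole of no $f_i$. Taking residues, we obtain vectors $v_\xi$, for $\xi\in X_\lambda$, with
\[ \sum_\xi v_\xi=\mathbf 1,\qquad Mv_\xi=\xi v_\xi,\qquad (v_\xi)_{\ell+1}=c_{\lambda,\xi}. \]

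Define
\[ \Psi_i=\sum_{\xi\in X_\lambda}\frac{(v_\xi)_i}{c_{\lambda,\xi}}\,\widetilde\Phi_{\lambda,\xi}\qquad(1\le i\le\ell+1). \]
By Lemma~\ref{lem:eigen},
\[ \mathcal L\Psi_i=(M\Psi)_i,\qquad \Psi_i|_{y=0}=\widetilde J_\lambda,\qquad \Psi_{\ell+1}=\widetilde J_\lambda . \]
Put $A_i=\Psi_i/\widetilde J_\lambda$ and $B_i=1-1/A_i$. Then $B_i$ is divisible by $y$, and $B_{\ell+1}=0$. Since $(A_i-A_j)/A_i=A_j(B_i-B_j)$, Lemma~\ref{lem:renewal} gives
\[ \frac{B_i}y-\nabla\log\widetilde J_\lambda-\T(B_i)=-\alpha\lambda_i+\sum_{j<i}A_j(B_i-B_j). \]
For $i=\ell+1$, this says that $\nabla\log\widetilde J_\lambda=\sum_{j\le\ell}A_jB_j$, which is \eqref{eq:rowsW}. Substituting it in the equation for $i\le\ell$ yields \eqref{eq:rowsB}.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:stanley}}

\begin{proof}[Proof of Theorem \ref{thm:stanley}]
For a rooted network without marks, let $\Y_i(\net)$ be $(-\alpha)^{\#\text{columns}}$ times the number of embeddings of $G(\net)$ in $\lambda$ which send the root to $i$. For a network with at least one mark, let $\Y_i(\net)=0$. Define $\Y(\net)$ for unrooted networks in the same way, without the condition on the root.

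The map $\Y_i$ is multiplicative, so it commutes with $\T$. It vanishes on the images of $\mk$, $\glue$ and $\rt$. Moreover, $\Y_i(\varepsilon)=-\alpha\lambda_i$ and $\Y(\cl\,\net)=\sum_{i\le\ell}\Y_i(\net)$.

In $\graft(\net,\net')$, each column which was adjacent to the root in $G(\net)$ becomes adjacent to two rows: the new root and the former root of $\net'$. If these are sent to $i$ and $j$, the two constraints on such a column amount to the single bound $\lambda_{\max(i,j)}$. Therefore
\[ \Y_i\big(\graft(\net,\net')\big)=\sum_{j=1}^\ell\Y_j(\net')\,\Y_{\max(i,j)}(\net). \]

It follows from \eqref{eq:rec} that the series $\Y_i(\bB)$ satisfy \eqref{eq:rowsB}. This system determines its solution degree by degree, so $\Y_i(\bB)=B_i$. By \eqref{eq:rowsW},
\[ \Y\big(\cl(\bA-1)\big)=\nabla\log\widetilde J_\lambda . \]
Now \eqref{eq:coef} and \eqref{eq:logF} give $\Y(\bH_\mu)=(-1)^{|\mu|}\kappa_\mu(\lambda)$. This is \eqref{eq:stanley} with the weights \eqref{eq:weights}. Their properties follow from Lemma~\ref{lem:rec}.
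\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dfs}]
Insert \eqref{eq:stanley} in \eqref{eq:moments}. Since $N_G$ is multiplicative on disjoint unions, a graph with $k$ components receives the coefficient
\[ (-1)^{|\mu|}(-\alpha)^{v_\circ(G)}\alpha^{-k}\,m(b,e), \]
where $m\in\N[b,e]$ is homogeneous of degree $g=|\mu|-\ell(\mu)+2k-v(G)$. We have $m(\alpha-1,\alpha)=(-\sqrt\alpha)^g\,m(\gamma,1)$. Collecting the signs and the powers of $\alpha$ gives the corollary, with $\wt_{\mu,G}=m(\gamma,1)$.
\end{proof}

\section{Formulas for connection coefficients}\label{sec:flows}

\subsection{An equation in three alphabets}
Put
\[ \tau=\sum_\lambda\frac{J_\lambda(p)J_\lambda(q)\widetilde J_\lambda(r)}{\langle J_\lambda,J_\lambda\rangle_\alpha},\qquad H=\sum_{\mu\ne\emptyset}(-1)^{|\mu|}H_\mu\frac{r_\mu}{z_\mu}. \]
By the Cauchy identity, $\alpha\log\tau=\sum_np_nq_n/n+H$. In each degree in $q$, the series of this subsection are polynomials in the other variables.

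Let $D=\sum_nn\,w^n\partial_{p_n}$. For an auxiliary variable $x$, let $\tr_x$ be the linear map which replaces $x^n$ by $p_n$ for all $n\ge1$.

\begin{proposition}\label{prop:three}
There is a series $B=B(w)$ divisible by $yw$ such that, with $A=1/(1-B)$,
\begin{equation}\label{eq:threeW}
\sum_kk\,y^k\partial_{r_k}H=\tr_x\big(A(x)-1\big)
\end{equation}
and
\begin{multline}\label{eq:threeB}
B=y\Big(-\sum_nq_nw^n-\tr_x\Big(A(x)\,\frac{xB(w)-wB(x)}{w-x}\Big)\\
+\T(B)-DH-A\,(b\,w\partial_w+eD)B\Big).
\end{multline}
\end{proposition}

\begin{proof}
Define
\[ \Psi=\sum_\lambda\frac{J_\lambda(q)}{\langle J_\lambda,J_\lambda\rangle_\alpha}\sum_{\xi\in X_\lambda}\frac{\Phi_{\lambda,\xi}(p,w)\,\widetilde\Phi_{\lambda,\xi}(r,y)}{c_{\lambda,\xi}} . \]
By Lemma~\ref{lem:eigen}, we have $\mathcal L\Psi=-\Gamma_{p,w}\Psi$ and $\Psi|_{w=0}=\Psi|_{y=0}=\tau$. Put $A=\Psi/\tau$ and $B=1-1/A$, so that $B$ is divisible by $yw$.

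We compute $\Gamma_{p,w}(\tau A)/(\tau A)$. The first term of $\Gamma_{p,w}$ contributes
\[ \frac1{A(w)}\tr_x\Big(x\,\frac{A(w)-A(x)}{w-x}\Big)=\tr_x\Big(xA(x)\,\frac{B(w)-B(x)}{w-x}\Big). \]
The two derivations contribute $\sum_nq_nw^n+DH+A(b\,w\partial_w+eD)B$. Together with Lemma~\ref{lem:renewal}, this gives
\begin{multline*}
\frac By-\nabla\log\tau-\T(B)=-\tr_x\Big(xA(x)\,\frac{B(w)-B(x)}{w-x}\Big)\\
-\sum_nq_nw^n-DH-A\,(b\,w\partial_w+eD)B .
\end{multline*}
At $w=0$ we obtain $\nabla\log\tau=\tr_x\big(A(x)B(x)\big)$, which is \eqref{eq:threeW}. We substitute this back and use
\[ x\,\frac{B(w)-B(x)}{w-x}-B(x)=\frac{xB(w)-wB(x)}{w-x} \]
to obtain \eqref{eq:threeB}.
\end{proof}

\subsection{Flows}
A \emph{flow} $f$ on a network assigns a non-negative real number to each edge, so that the inflow equals the outflow at each hub. It is \emph{positive} if all these numbers are positive. Its \emph{weight} is
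\[ \omega(f)=\prod_{\text{marks }S}\ \sum_{\sigma\in S}f(\sigma). \]
Define
\[ \Fl(\net)=(-1)^{\delta(\net)}\sum_f\omega(f)\prod_{\text{rows }a}p_{\mathrm{in}(a)}\prod_{\text{columns }c}q_{\mathrm{out}(c)}, \]
where $f$ runs over the positive integer flows. In a rooted network, the root $a$ contributes $w^{\mathrm{in}(a)}$ in place of $p_{\mathrm{in}(a)}$. Because the network is acyclic, each monomial comes from finitely many flows.

\begin{proposition}\label{prop:flows}
For every non-empty partition $\mu$,
\[ H_\mu=(-1)^{|\mu|}\sum_\net m_{\mu,\net}\Fl(\net). \]
\end{proposition}

\begin{proof}
The map $\Fl$ is multiplicative on rooted networks. Write $F=\Fl(\net)$ and $F'=\Fl(\net')$. Each of $\varepsilon$, $\mk$, $\glue$, $\rt$ and $\graft$ adds $1$ to $\delta$. The definitions then give
\begin{gather*}
\Fl(\varepsilon)=-\sum_nq_nw^n,\qquad \Fl(\cl\,\net)=\tr_xF(x),\\
\Fl(\mk\,\net)=-w\partial_wF,\qquad \Fl(\glue\,\net)=-DF,\qquad \Fl(\rt\,\net)=-DF .
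\end{gather*}
In $\graft(\net,\net')$, an inflow $n$ at the new hub is split into two positive integers. Since $\sum_{j=1}^{n-1}w^jx^{n-j}=(xw^n-wx^n)/(w-x)$, we get
\[ \Fl\big(\graft(\net,\net')\big)=-\tr_x\Big(F'(x)\,\frac{xF(w)-wF(x)}{w-x}\Big). \]

Hence the pair $(\Fl(\bB),\Fl(\bH))$ satisfies \eqref{eq:threeB}. By \eqref{eq:AH}, it also satisfies
\begin{equation}\label{eq:HfromA}
H=\sum_{\mu\ne\emptyset}\big(\tr_x(A(x)-1)\big)_\mu\,\frac{r_\mu}{z_\mu}.
\end{equation}
The pair $(B,H)$ of Proposition~\ref{prop:three} satisfies the same two equations, by \eqref{eq:threeW} and \eqref{eq:coef}. These equations determine their solution by induction on the degree in $y$ and $r$: the parts of $B$ of degree at most $m$ give the part of $H$ of degree $m$, and then the part of $B$ of degree $m+1$. Therefore $\Fl(\bH)=H$.
\end{proof}

\subsection{Reciprocity}
A \emph{labelling} $\theta$ of a network assigns a positive integer to each row and each column. It has \emph{type} $(\rho,\nu)$ if the row labels are the parts of $\rho$ and the column labels are the parts of $\nu$. Let $Q=Q(\net,\theta)$ be the polytope of flows whose inflows at the rows and outflows at the columns are the labels. We call $\theta$ \emph{feasible} if $Q$ contains a positive flow.

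\begin{lemma}\label{lem:reciprocity}
Let $\theta$ be feasible, and put $k=\delta(\net)-v(\net)+1$. There is a polynomial $E_{\net,\theta}\in\Q[t]$ of degree at most $k$ such that:
\begin{enumerate}[label=(\alph*)]
\item for every integer $t\ge0$, $E_{\net,\theta}(t)$ is the total weight of the integer flows in $tQ$;
\item for every integer $t\ge1$, $(-1)^kE_{\net,\theta}(-t)$ is the total weight of the positive integer flows in $tQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Incidence matrices of directed graphs are totally unimodular, so $Q$ has integer vertices. As $\theta$ is feasible, the relative interior of $Q$ is the set of its positive flows. As $\net$ is connected,
\[ \dim Q=\#\text{edges}-\#\text{hubs}-v(\net)+1 . \]
Write $\omega=l_1\cdots l_m$, with one linear form for each mark. Then $k=\dim Q+m$.

For $I\subseteq\{1,\dots,m\}$, let
\[ Q_I=\{(f,u): f\in Q,\ 0\le u_i\le l_i(f)\text{ for }i\in I\}. \]
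This is a polytope of dimension $\dim Q+|I|$ with integer vertices. Let $L_I$ be its Ehrhart polynomial. For $t\ge0$, the number $L_I(t)$ is the sum of $\prod_{i\in I}(l_i(f)+1)$ over the integer flows $f\in tQ$.

By Ehrhart--Macdonald reciprocity \cite[Theorem 4.1]{BR15}, for $t\ge1$ the number $(-1)^{\dim Q+|I|}L_I(-t)$ counts the interior lattice points of $tQ_I$. So it is the sum of $\prod_{i\in I}(l_i(f)-1)$ over the positive integer flows $f\in tQ$.

The polynomial $E_{\net,\theta}=\sum_I(-1)^{m-|I|}L_I$ therefore satisfies (a) and (b).
\end{proof}

\subsection{End of proof of Theorem \ref{thm:dilation}}

\begin{proof}[Proof of Theorem \ref{thm:dilation}]
Define
\begin{equation}\label{eq:P}
P^\mu_{\rho,\nu}(t)=(-1)^d\sum_\net m_{\mu,\net}\sum_\theta E_{\net,\theta}(-t),
\end{equation}
where $\theta$ runs over the feasible labellings of $\net$ of type $(\rho,\nu)$. Only networks with $v(\net)=\ell(\rho)+\ell(\nu)$ contribute. The bound on the degree in $t$ and the homogeneity in $b,e$ follow from Lemma~\ref{lem:rec}.

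Let $t\ge1$. The flows which contribute to $[p_{t\rho}q_{t\nu}]\Fl(\net)$ are the positive integer flows in the polytopes $tQ(\net,\theta)$, with $\theta$ of type $(\rho,\nu)$. There are none if $\theta$ is not feasible. By Proposition~\ref{prop:flows} and Lemma~\ref{lem:reciprocity}(b), a feasible pair $(\net,\theta)$ contributes
\[ (-1)^{|\mu|}(-1)^{\delta(\net)}(-1)^{\delta(\net)-v(\net)+1}m_{\mu,\net}\,E_{\net,\theta}(-t)=(-1)^dm_{\mu,\net}\,E_{\net,\theta}(-t) \]
to $[p_{t\rho}q_{t\nu}]H_\mu$. This proves (a).

Let $t\ge0$. By \eqref{eq:P} and Lemma~\ref{lem:reciprocity}(a),
\begin{equation}\label{eq:count}
(-1)^dP^\mu_{\rho,\nu}(-t)=\sum_\net m_{\mu,\net}\sum_{\theta\text{ feasible}}\ \ \sum_{\substack{f\in tQ(\net,\theta)\\ f\text{ integer}}}\omega(f).
\end{equation}
The right-hand side belongs to $\N[b,e]$, which proves (b).
\end{proof}

\section{Kerov polynomials}\label{sec:kerov}

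\subsection{Extraction of the coefficients}
Let $\nu\vdash n$, and let $s_i$ be the number of parts of $\nu$ equal to $i-1$. Let $G$ be a connected bipartite graph with $n$ row vertices and $\ell(\nu)$ column vertices. A labelling of its column vertices by the parts of $\nu$ is \emph{expanding} if every non-empty proper set $C$ of column vertices has more neighbours than the sum of the labels in $C$.

Let $\chi_\nu(G)$ be the number of expanding labellings, and let $\chi_\nu(G)=0$ if $G$ has other numbers of vertices. We use the following published result.

\begin{lemma}[{\cite{DFS10}, in the form of \cite[Lemma 4.2]{FS11}}]\label{lem:extract}
Let $F=\sum_Ga_GN_G$ be a finite linear combination over connected bipartite graphs. If $F$ is a polynomial in the free cumulants, then
\[ \big[R_2^{s_2}R_3^{s_3}\cdots\big]F=(-1)^{n+1}\sum_Ga_G\,\chi_\nu(G). \]
\end{lemma}

The next lemma transfers to networks a reformulation of the expanding condition given in \cite{DFS10}.

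\begin{lemma}\label{lem:hall}
A labelling of a network $\net$ of type $(1^n,\nu)$ is feasible if and only if its restriction to the columns is expanding for $G(\net)$.
\end{lemma}

\begin{proof}
Call a \emph{plan} an assignment of positive numbers to the edges of $G(\net)$ whose sum at each vertex is the label of that vertex.

Every edge of $\net$ lies on a directed path from a column to a row. So a plan gives a positive flow: spread the amount carried by each edge of $G(\net)$ over all the corresponding paths. Conversely, a positive flow can be split proportionally at each hub. This gives a positive amount to every path from a column to a row, and hence a plan. It remains to show that a plan exists exactly when the labelling is expanding.

Suppose that a plan exists, and let $C$ be a non-empty proper set of columns. The sum of the labels in $C$ is at most the number of neighbours of $C$. In case of equality, no other column is adjacent to these neighbours, which contradicts the connectivity of $G(\net)$.

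Conversely, suppose that the labelling is expanding. Put a small amount $\eta>0$ on every edge of $G(\net)$, and decrease the labels accordingly. The two totals remain equal, and the strict inequalities persist if $\eta$ is small enough. By the weighted form of Hall's theorem, the decreased labels are realized by non-negative numbers on the edges. Adding $\eta$ back gives a plan.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:kerov}}

\begin{proof}[Proof of Theorem \ref{thm:kerov}]
Fix $\alpha$ and put
\[ F=(-1)^{|\mu|}\sum_G(-1)^{v_\circ(G)}m_{\mu,G}\,N_G . \]
On a diagram with Stanley's coordinates $\mathbf p\times\mathbf q$, the functions $N_G$ and $R_k$ are polynomials in $\mathbf p$ and $\mathbf q$, and $N_G$ is homogeneous of degree $v_\circ(G)$ in $\mathbf q$; see \cite{FS11}. Theorem~\ref{thm:stanley} says that $F$ and $K_\mu(R_2,R_3,\dots)$ agree on $\mathbf p\times\alpha\mathbf q$ whenever $\mathbf p\times\mathbf q$ is a Young diagram. So they agree as polynomials in $\mathbf p$ and $\mathbf q$, and hence on all Young diagrams.

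Lemma~\ref{lem:extract} now gives, with $d=|\mu|+1-n-\ell(\nu)$,
\[ \big[R_2^{s_2}R_3^{s_3}\cdots\big]K_\mu=(-1)^d\sum_Gm_{\mu,G}\,\chi_\nu(G). \]

On the other hand, take $\rho=1^n$ and $t=0$ in \eqref{eq:count}. The only flow is the zero flow. Its weight is $1$ if the network has no marks, and $0$ otherwise. By Lemma~\ref{lem:hall} and \eqref{eq:weights},
\[ (-1)^dP^\mu_{1^n,\nu}(0)=\sum_{\net\text{ without marks}}m_{\mu,\net}\,\chi_\nu\big(G(\net)\big)=\sum_Gm_{\mu,G}\,\chi_\nu(G). \]
Comparing the last two displays proves the theorem.
\end{proof}

\end{document}
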